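\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[textwidth=6.1in,textheight=8.9in,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TR}{\operatorname{TR}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\TP}{\operatorname{TP}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\holim}{\operatorname*{holim}}
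\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathbf K}
\newcommand{\QZ}{\Q_p/\Z_p}

\begin{document}
\title[Hesselholt's Galois descent conjecture]{Hesselholt's Galois descent conjecture for TR of local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $K$ be a complete discretely valued field of characteristic zero with
perfect residue field of characteristic $p$, where $p$ is any prime.
We prove Hesselholt's conjecture that, in positive degrees, the pro-groups
$\TR^\bullet_q(\OO_K|K;\QZ)$ are the Galois invariants of those of an
algebraic closure, and that the higher Galois cohomology vanishes.
We also determine the failure of descent at each finite level.
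\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:introduction}
Let $p$ be a prime and let $K$ be a complete discretely valued field of
characteristic zero with perfect residue field $k$ of characteristic $p$.
Fix an algebraic closure $\overline K$, with completion $C$ and Galois group
$G_K$. For a finite extension $L/K$ with residue field $k_L$, put
\[
X_L=\THH(\OO_L|L;\Z_p),\qquad \TR^n(X_L)=X_L^{C_{p^{n-1}}}.
\]
Here $X_L$ is the $p$-completion of the cyclotomic spectrum of Hesselholt and
Madsen \cite[Section~1.5]{HM03}. It is functorial in $L$ and lies in a cofiber
sequence of cyclotomic spectra
\begin{equation}\label{eq:localization}
\THH(k_L)\longrightarrow\THH(\OO_L;\Z_p)\longrightarrow X_L,
\end{equation}
whose first map is the transfer. For $\Lambda=\Z/p$ or $\QZ$, we abbreviate
\[
\TR^n_q(L;\Lambda)=\pi_q(\TR^n(X_L);\Lambda),\qquad
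\TR^n_q(\overline K;\Lambda)=\colim_{L\subset\overline K}\TR^n_q(L;\Lambda).
\]
The second group is a discrete $G_K$-module. The canonical maps
\begin{equation}\label{eq:iota}
\iota:\TR^n_q(K;\QZ)\longrightarrow\TR^n_q(\overline K;\QZ)^{G_K}
\end{equation}
commute with cyclotomic restriction $R$, which lowers $n$ by one.

In his 2002 ICM address, Hesselholt conjectured that for $q>0$ the maps
\eqref{eq:iota} form an isomorphism of pro-abelian groups, and that the higher
cohomology of $G_K$ with coefficients in $\TR^\bullet_q(\overline K;\QZ)$
vanishes \cite[Conjecture~5.1]{HesICM}. Our main theorem proves this
conjecture in a more precise form.

\begin{theorem}\label{thm:main}
Let $p$ be any prime and let $K$ be as above. There is a $p$-primary torsion
abelian group $N_K$, with an endomorphism $V$, such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $n,q,j\ge1$,
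\[
H^j\bigl(G_K,\TR^n_q(\overline K;\QZ)\bigr)=0.
\]
If $q$ is odd, the source and target of \eqref{eq:iota} are zero.
\item For all $n,i\ge1$, there is an exact sequence
\[
0\longrightarrow\TR^n_{2i}(K;\QZ)\xrightarrow{\ \iota\ }
\TR^n_{2i}(\overline K;\QZ)^{G_K}\longrightarrow N_K[p^n]\longrightarrow0.
\]
On the last term, $R$ induces $p^iV:N_K[p^{n+1}]\to N_K[p^n]$.
The group $N_K[p]$ is infinite.
\item There is an integer $c\ge1$, depending on $K$, with $V^c(N_K[p])=0$.
The map $R^m$ from the cokernel of $\iota$ at level $n+m$ to the cokernel at
level $n$ is zero if $i\ge2$ and $m\ge n$, and if $i=1$ and $m\ge cn$.
\end{enumerate}
In particular, \eqref{eq:iota} is an isomorphism of pro-abelian groups for
every $q>0$, although for even $q>0$ it is not surjective at any level.
\end{theorem}

Several supporting steps use Tate compression, which Zhang applied to
perfectoid $\THH$ \cite[Section~2]{ZhangTHH}, following
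\cite[Theorem~4.7]{ZhangHZ} and \cite[Corollary~II.4.7]{NS}.
It presents $\TR^n$ as the limit of a zigzag of homotopy fixed-point and Tate
spectra, in which $R$ deletes one vertex and one edge.
For a perfect $\F_p$-algebra, Zhang recovers all finite levels from the limit
along $R$, which is an Eilenberg--Mac Lane spectrum \cite[Appendix~C]{ZhangTHH}.
We show that the obstruction to Galois descent has the same shape: its limit
along $R$, formed over each finite extension, has a single homotopy group.
The zigzag is then used to remove the odd-degree groups, and Zhang's formula
for $R$ over $\OO_C$ is used to prove that $V$ is nilpotent on $N_K[p]$.

The closest earlier result is due to Mathew \cite[Theorem~1.9]{MathewTR}.
For odd $p$, he proved that the mod~$p$ reduction of
$\holim_R\TR^n(X_K)$ is the connective cover of the totalization of the
corresponding cosimplicial spectrum for $\overline K/K$. He noted that
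Hesselholt's conjecture is stronger. Subsection~\ref{subsec:limit} and
Appendix~\ref{app:power-series} adapt his method, and three ideas there are his:
the passage to curves on $K$-theory, the use of the norm residue theorem on the
generic fiber, and the use of an uncompleted form of $\TR$.

A statement about limits does not by itself give a statement about pro-groups.
For example, the tower $(k[[x]],x)$ has vanishing $\lim$ and $\lim^1$ and is
not pro-zero. In degree $q=2$ the mod~$p$ obstruction is the tower
$(N_K[p],V)$, and Theorem~\ref{thm:main}(iii) says that it does not behave in
this way. To our knowledge, the pro-isomorphism, the exact sequences at finite
level, and the case $p=2$ are new.

The theorem is also related to the de Rham--Witt complex and to $p$-adic Hodge
theory. For odd $p$, Hesselholt and Madsen \cite{HM03} described
$\TR^\bullet_*(K;\Z/p)$ by logarithmic de Rham--Witt forms, and Hesselholt
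\cite{HesLocal} determined the Galois modules $\TR^n_*(\overline K;\QZ)$.
The case $q=2$ of the conjecture concerns descent for torsion de Rham--Witt
one-forms. A companion conjecture \cite{HesWitt}, on the first cohomology of the
Witt vectors of $\OO_L$ for a finite Galois extension $L/K$, was proved by
Hogadi and Pisolkar \cite{HP}.
Proposition~\ref{prop:integral} restates our result with $\Z_p$-coefficients.
For $n=1$ it is an integral refinement of Tate's theorem \cite{Tate} that
$C(i)$ has no Galois cohomology for $i>0$; see \cite{BSSW} for bounds on the
torsion in the cohomology of $\OO_C(i)$.
Along the way we prove that $\pi_{2i}\TR^n(X_K)=0$ for $i>0$. The analogous
statement for $\Z$ is due to Angeltveit, Gerhardt and Hesselholt \cite{AGH}.

We fix the following notation. Cyclotomic spectra are connective and
$p$-complete, with Frobenius $\varphi$, and $\T$ is the circle group.
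A spectrum is \emph{$r$-truncated} if its homotopy vanishes above degree $r$.
A $p$-complete spectrum is $r$-truncated if its mod~$p$ reduction is.
We write $Y_\Lambda$ for $Y/p$ or $Y/p^\infty$, according as $\Lambda=\Z/p$ or
$\QZ$. Let $v:\Sigma^d\mathbb S/p\to\mathbb S/p$ be an Adams self-map, with
$d=2p-2$ for odd $p$ and $d=8$ for $p=2$, so that
$(Y/p)[v^{-1}]\simeq(L_{K(1)}Y)/p$. Algebraic $K$-theory is written $\KK$.
The homotopy groups of $\TR^n(X_L)_\Lambda$ are $W(k)$-modules through
$W(k)\to W_n(\OO_K)$, and $R$ and the action of $G_K$ are $W(k)$-linear.
Lengths are taken over $W(k)$.

Section~\ref{sec:compression} records the consequences of Tate compression that
we need, and Section~\ref{sec:descent} proves Theorem~\ref{thm:main}.
Two inputs are deferred. Appendix~\ref{app:perfectoid} contains the computation
for $\OO_C$, and Appendix~\ref{app:power-series} contains the arguments from
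algebraic $K$-theory.

\section{Tate compression}\label{sec:compression}

Let $X$ be a cyclotomic spectrum. For $j\ge1$, write
\[
\ell=\can:X^{hC_{p^j}}\longrightarrow X^{tC_{p^j}},\qquad
\rho=\varphi^{hC_{p^{j-1}}}:X^{hC_{p^{j-1}}}\longrightarrow
(X^{tC_p})^{hC_{p^{j-1}}}\simeq X^{tC_{p^j}},
\]
where the equivalence is \cite[Lemma~II.4.1]{NS}. By
\cite[Corollary~II.4.7]{NS}, or \cite[Proposition~2.1]{ZhangTHH},
\begin{equation}\label{eq:compression}
\TR^n(X)\simeq\holim\bigl(
X^{hC_{p^{n-1}}}\xrightarrow{\ell}X^{tC_{p^{n-1}}}\xleftarrow{\rho}
X^{hC_{p^{n-2}}}\to\cdots\to X^{tC_p}\xleftarrow{\rho}X\bigr).
\end{equation}
Following \cite{ZhangTHH}, we call the homotopy fixed-point spectra
\emph{vertices} and the Tate spectra \emph{edges}, and we call $\ell-\rho$ the
\emph{incidence map}. The map $R$ forgets the first vertex and the first edge.

The zigzag can be filtered from either end.

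\begin{proposition}\label{prop:two-ends}
Let $X$ be a cyclotomic spectrum and $n\ge1$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The fiber of $R:\TR^{n+1}(X)\to\TR^n(X)$ is $X_{hC_{p^n}}$.
\item If the fiber of $\varphi:X\to X^{tC_p}$ is $r$-truncated, then so is the
fiber of the projection $\TR^n(X)\to X^{hC_{p^{n-1}}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The fiber in (1) is the fiber of $\ell$ at the first vertex. The fiber in (2)
has a finite filtration whose quotients are the fibers
$\fib(\varphi)^{hC_{p^j}}$ of the maps $\rho$. Homotopy fixed points preserve
$r$-truncated spectra.
\end{proof}

By (1) and induction, $\TR^n(X)/p$ commutes with filtered colimits in $X$.
Put
\[
\RR(X)=\holim_{n,\,R}\TR^n(X).
\]
This spectrum has a residual $\T$-action, and the transfers give a natural
$\T$-equivariant map $V:\RR(X)_{hC_p}\to\RR(X)$ \cite{AN}. We write $V$ also for
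its composite with $\RR(X)\to\RR(X)_{hC_p}$. The finite levels are recovered
from $V$ as follows; see \cite[Section~5]{AN} and \cite[Section~3]{HesCircle}.

\begin{proposition}\label{prop:limit}
There are cofiber sequences, natural in $X$,
\[
\RR(X)_{hC_{p^n}}\xrightarrow{\ V^n\ }\RR(X)\longrightarrow\TR^n(X)
\]
after $p$-completion. The map $R$ is induced by the identity of $\RR(X)$ and by
\[
V_{hC_{p^n}}:\RR(X)_{hC_{p^{n+1}}}=(\RR(X)_{hC_p})_{hC_{p^n}}
\longrightarrow\RR(X)_{hC_{p^n}}.
\]
\end{proposition}

\begin{proof}
The transfer $\TR^j(X)_{hC_{p^n}}\to\TR^{j+n}(X)$ commutes with $R$ and lifts to
the fiber of $R^j$. On the fibers in Proposition~\ref{prop:two-ends}(1), it
induces the equivalences $(X_{hC_{p^l}})_{hC_{p^n}}\simeq X_{hC_{p^{l+n}}}$.
By induction on $j$, it identifies $\TR^j(X)_{hC_{p^n}}$ with the fiber of
$R^j$. Homotopy orbits of a finite group commute with limits of towers of
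connective spectra, so we may pass to the limit over $j$. The last assertion is
the transitivity of transfers.
\end{proof}

These cofibers are explicit when there is only one homotopy group.

\begin{proposition}\label{prop:one-group}
Let $\NN$ be a spectrum with $\T$-action whose only homotopy group is
$N=\pi_{-1}\NN$, and let $V:\NN_{hC_p}\to\NN$ be $\T$-equivariant. Put
$D_n=\cofib(V^n:\NN_{hC_{p^n}}\to\NN)$. For $q\ge1$,
\[
\pi_qD_n\cong H_q(C_{p^n};N)\cong
\begin{cases}N/p^n,&q\text{ odd},\\ N[p^n],&q\text{ even},\end{cases}
\]
and the transition map $\pi_qD_{n+1}\to\pi_qD_n$ is $p^{\lfloor q/2\rfloor}V$.
\end{proposition}

\begin{proof}
The action on $\NN$ is trivial, since $B\T$ is simply connected and the
automorphisms of $\NN$ form a discrete space. For $q\ge1$, the boundary map gives
$\pi_qD_n\cong\pi_{q-1}\NN_{hC_{p^n}}=H_q(C_{p^n};N)$.
The map $V$ factors equivariantly through the Postnikov truncation of
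$\NN_{hC_p}$, which is the projection $\NN_{hC_p}\to\NN$. Hence the transition
map is induced by the surjection $C_{p^{n+1}}\to C_{p^n}$ and the endomorphism
$V$ of $N$. On the complexes obtained from the standard periodic resolutions,
this surjection induces multiplication by $p^{\lfloor q/2\rfloor}$ in degree $q$.
\end{proof}

\section{Galois descent}\label{sec:descent}

We first treat an algebraically closed residue field. We compute the obstruction
to descent for the limit along $R$, and from it the obstruction at each finite
level. We then remove the odd degrees and prove the nilpotence of $V$.
The general case follows by unramified descent.

\subsection{The Galois modules}
In this subsection $k$ is any perfect field of characteristic $p$.

\begin{lemma}\label{lem:finite}
Let $L/K$ be finite.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item We have $\pi_0\TR^n(X_L)=W_n(\OO_L)$, and $\pi_q\TR^n(X_L)$ has finite
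length for $q>0$. Moreover $\pi_{2i}X_L=0$ for $i>0$.
\item The maps
$\THH(\OO_C)\leftarrow\colim_L\THH(\OO_L)\to\colim_LX_L$
are equivalences modulo $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\pi_q\THH(\OO_L;\Z_p)$ is $\OO_L$ for $q=0$, has finite length
for odd $q$, and is zero otherwise \cite{LM,KN}. Also $\pi_*\THH(k_L)$ is
polynomial over $k_L$ on a class of degree two. For $n=1$, the claims follow
from \eqref{eq:localization}. For general $n$, the homotopy orbit spectral
sequence shows that $\pi_q(X_L)_{hC_{p^j}}$ has finite length for $q>0$; here
$W(k)$ acts through a power of Frobenius, which does not change lengths.
Now use Proposition~\ref{prop:two-ends}(1). On $\pi_0$, the transfer
$W_n(k_L)\to W_n(\OO_L)$ is zero because its target is $p$-torsionfree.

(2) The first map is a mod~$p$ equivalence because $\OO_C$ is the
$p$-completion of $\OO_{\overline K}$. The fiber of $\THH(\OO_L;\Z_p)\to X_L$ is
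$\THH$ of the exact category of finite-length $\OO_L$-modules, identified with
$\THH(k_L)$ by d\'evissage \cite[Section~1.5]{HM03}. If $L'/L$ has ramification
index $e$, base change sends $k_L$ to a module filtered by $e$ copies of
$k_{L'}$. By additivity, the transition map on the fibers is divisible by $e$.
So their colimit is zero.
\end{proof}

Put $T^i_n=\pi_{2i}\TR^n(\OO_C;\Z_p)$ for $i\ge0$. By
Proposition~\ref{prop:perfectoid}, these groups are $p$-torsionfree and the odd
groups vanish. Lemma~\ref{lem:finite}(2) therefore gives
\begin{equation}\label{eq:modules}
\TR^n_{2i}(\overline K;\Lambda)=T^i_n\otimes\Lambda,\qquad
\TR^n_{2i+1}(\overline K;\Lambda)=0.
\end{equation}

\subsection{Descent for the limit along $R$}\label{subsec:limit}
From here to the end of Subsection~\ref{subsec:nilpotence}, assume that $k$ is
algebraically closed, and write $G=G_K$. Then $\cd_pG\le1$ by Lang's theorem
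\cite[II.3.3]{Serre}.

\begin{definition}\label{def:fixed-points}
Let $Z$ be a functor from finite extensions of $K$ to spectra with $p$-primary
torsion homotopy groups. Extend it to finite \'etale $K$-algebras by taking
products. With $L$ running over the finite Galois extensions in $\overline K$, put
\[
\overline Z=\colim_LZ(L),\qquad
Z^{hG}=\operatorname{Tot}\,\colim_LZ\bigl(L^{\otimes_K(\bullet+1)}\bigr).
\]
The coaugmentation gives a map $Z(K)\to Z^{hG}$.
\end{definition}

The Bousfield--Kan spectral sequence has $E_2$-term $H^s(G,\pi_t\overline Z)$.
It reduces to exact sequences
\begin{equation}\label{eq:two-rows}
0\longrightarrow H^1(G,\pi_{q+1}\overline Z)\longrightarrow\pi_qZ^{hG}
\longrightarrow H^0(G,\pi_q\overline Z)\longrightarrow0.
\end{equation}
The functor $Z\mapsto Z^{hG}$ is exact, and by \eqref{eq:two-rows} it preserves
filtered colimits. Hence it preserves all colimits, and in particular homotopy
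orbits.

We apply this to $M(L)=\RR(X_L)$ and to $E(L)=(M(L)/p)[v^{-1}]$. Towers of
modules of finite length have no $\lim^1$. So by Lemma~\ref{lem:finite}, $M(L)$
is connective, $\pi_0M(L)=W(\OO_L)$, and
\begin{equation}\label{eq:no-lim-one}
\pi_q(M(L)/p)=\lim_n\TR^n_q(L;\Z/p).
\end{equation}
The following input is proved in Appendix~\ref{app:power-series}.

\begin{proposition}\label{prop:input}
For every finite $L/K$, the map $M(L)/p\to E(L)$ is a connective cover.
The map $E(K)\to E^{hG}$ is an equivalence.
\end{proposition}

Define
\[
\NN_\Lambda=\cofib\bigl(M(K)_\Lambda\to(M_\Lambda)^{hG}\bigr),\qquad
\widetilde W=\colim_LW(\OO_L),\qquad
N=H^1(G,\widetilde W\otimes\QZ).
\]
The spectrum $\NN_\Lambda$ inherits a $\T$-action and a map
$V:(\NN_\Lambda)_{hC_p}\to\NN_\Lambda$.

\begin{proposition}\label{prop:obstruction}
The only homotopy group of $\NN_\Lambda$ is
$\pi_{-1}\NN_\Lambda=H^1(G,\widetilde W\otimes\Lambda)$.
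The group $N$ is divisible, and $\pi_{-1}\NN_{\Z/p}=N[p]$. Moreover
\[
\bigcap_{m\ge0}V^m(N[p])=0.
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:input} there is a cofiber sequence
\[
(M/p)^{hG}\longrightarrow E^{hG}\longrightarrow(\tau_{\le-1}E)^{hG},
\]
and its last term is $(-1)$-truncated. So the first map is bijective on $\pi_q$
for $q\ge0$ and injective on $\pi_{-1}$. The composite
$M(K)/p\to(M/p)^{hG}\to E^{hG}\simeq E(K)$ is a connective cover.
Hence $M(K)/p\to(M/p)^{hG}$ is bijective on $\pi_q$ for $q\ge0$.
By \eqref{eq:two-rows}, the only negative homotopy group of $(M/p)^{hG}$ is
$H^1(G,\widetilde W/p)$, in degree $-1$. This proves the first claim for
$\Lambda=\Z/p$. It follows for $\Z/p^r$ by induction and for $\QZ$ by taking
the colimit. The cofiber sequence
$\NN_{\Z/p}\to\NN_{\QZ}\xrightarrow{p}\NN_{\QZ}$ then gives the second claim.

We have also obtained an injection
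\[
N[p]=\pi_{-1}(M/p)^{hG}\hookrightarrow\pi_{-1}E(K)
\xrightarrow[\cong]{\ v\ }\pi_{d-1}E(K)\cong\pi_{d-1}(M(K)/p).
\]
It commutes with $V$, because $V$ is a natural self-map of the spectra $M(L)$.
By Proposition~\ref{prop:limit}, the image of $V^m$ on $\pi_{d-1}(M(K)/p)$ maps
to zero in $\TR^m_{d-1}(K;\Z/p)$. The last claim follows from
\eqref{eq:no-lim-one}.
\end{proof}

\subsection{Descent at finite level}\label{subsec:finite-level}
Let $Y_n(\Lambda)$ be the result of applying Definition~\ref{def:fixed-points}
to $L\mapsto\TR^n(X_L)_\Lambda$, and define $D_n(\Lambda)$ by the cofiber
sequence
\begin{equation}\label{eq:defect}
\TR^n(X_K)_\Lambda\longrightarrow Y_n(\Lambda)\longrightarrow D_n(\Lambda).
\end{equation}
By \eqref{eq:modules} and \eqref{eq:two-rows}, for $i\ge0$,
\begin{equation}\label{eq:target}
\pi_{2i}Y_n(\Lambda)=H^0(G,T^i_n\otimes\Lambda),\qquad
\pi_{2i-1}Y_n(\Lambda)=H^1(G,T^i_n\otimes\Lambda).
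\end{equation}
On $\pi_{2i}$, the first map of \eqref{eq:defect} is the canonical one.

The third term is computed by the group $N$.

\begin{proposition}\label{prop:defect}
Let $n,q\ge1$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The group $\pi_qD_n(\QZ)$ is zero for odd $q$. For $q=2i$ it is $N[p^n]$,
and $R$ induces $p^iV$.
\item We have $\pi_qD_n(\Z/p)=N[p]$. The map $R$ induces $V$ for $q=1$ and zero
for $q\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:limit} to each $X_L$. Since $(-)^{hG}$ commutes with
homotopy orbits, $D_n(\Lambda)$ is the cofiber of
$V^n:(\NN_\Lambda)_{hC_{p^n}}\to\NN_\Lambda$, compatibly with $R$.
Now combine Propositions~\ref{prop:one-group} and~\ref{prop:obstruction}.
\end{proof}

We return to the zigzag to show that the long exact sequence of
\eqref{eq:defect} breaks into short exact sequences.

\begin{proposition}\label{prop:even}
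For $n,i\ge1$, we have $\pi_{2i}\TR^n(X_K)=0$. Consequently
$\TR^n_q(K;\QZ)=0$ for all odd $q$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:finite}(2) gives a map of cyclotomic spectra
$X_K\to\THH(\OO_C;\Z_p)$. Let $Z$ be its cofiber. With $\QZ$-coefficients, the
source has homotopy only in even degrees by Lemma~\ref{lem:finite}(1). The
target also has homotopy only in even degrees, and these groups are divisible.
The map is injective on them, by \eqref{eq:target} and the vanishing of
$\pi_qD_1(\QZ)$ for odd $q\ge1$. So the homotopy groups of $Z/p^\infty$ are
divisible and lie in even degrees. Hence $Z/p$ has no odd homotopy.
As $Z$ is $p$-complete, $\pi_*Z$ is $p$-torsionfree and lies in even degrees.

The group $C_{p^j}$ acts trivially on $\pi_*Z$, since the action extends to $\T$.
Thus $H^s(C_{p^j};\pi_tZ)=0$ unless $s$ and $t$ are both even, and no vertex
$Z^{hC_{p^j}}$ has odd homotopy.

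The fiber of $\varphi$ is $0$-truncated for $\THH(\OO_K;\Z_p)$, by
\cite[Corollary~1.5]{MathewTR}. For $\THH(k)$ and $\THH(\OO_C;\Z_p)$, the map
$\varphi$ is a connective cover \cite[Proposition~6.2]{BMS}. By
\eqref{eq:localization}, the fiber of $\varphi$ is $0$-truncated for $X_K$, and
so it is $1$-truncated for $Z$. Proposition~\ref{prop:two-ends}(2) now gives
\[
\pi_{2i+1}\TR^n(Z)\hookrightarrow\pi_{2i+1}Z^{hC_{p^{n-1}}}=0\qquad(i\ge1).
\]
Therefore $\pi_{2i}\TR^n(X_K)$ injects into $T^i_n$. The first group has finite
length and the second is $p$-torsionfree, so the first is zero.
For the last assertion, the odd homotopy groups of $\TR^n(X_K)$ are torsion, and
the even ones are zero except for the $p$-torsionfree group $W_n(\OO_K)$.
\end{proof}

We can now read off the cohomology in positive degrees.

\begin{proposition}\label{prop:sequence}
For $n,i,j\ge1$, we have $H^j(G,T^i_n\otimes\QZ)=0$, and there is an exact
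sequence
\[
0\longrightarrow\TR^n_{2i}(K;\QZ)\xrightarrow{\ \iota\ }
(T^i_n\otimes\QZ)^G\longrightarrow N[p^n]\longrightarrow0,
\]
in which $R$ induces $p^iV$ on the last term.
\end{proposition}

\begin{proof}
For $j\ge2$ the vanishing follows from $\cd_pG\le1$. Take $\Lambda=\QZ$ in
\eqref{eq:defect}. By Propositions~\ref{prop:even} and~\ref{prop:defect}(1),
the outer terms have no homotopy in odd positive degrees. Hence neither does the
middle term, which is the case $j=1$ by \eqref{eq:target}. The even degrees give
the exact sequence.
\end{proof}

\subsection{Nilpotence of the Verschiebung}\label{subsec:nilpotence}
For $i\ge2$, the factor $p^i$ already makes the cokernels pro-zero. For $i=1$
it does not, because $p:N[p^{n+1}]\to N[p^n]$ is surjective. We treat this case
by comparing degree $2$ with degree $2p$ over $\OO_C$.

\begin{proposition}\label{prop:nilpotent}
There is an integer $c\ge1$ with $V^c(N[p])=0$.
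\end{proposition}

\begin{proof}
The map $W_n(\OO_K)/p\to W_n(\OO_{\overline K})/p$ is injective, because
$W_n(\OO_{\overline K})$ is $p$-torsionfree with invariants $W_n(\OO_K)$.
So \eqref{eq:defect} and \eqref{eq:target} give
\[
Q_n:=\pi_1D_n(\Z/p)=
\operatorname{coker}\bigl(\TR^n_1(K;\Z/p)\to H^1(G,T^1_n/p)\bigr).
\]
These groups form a tower of $W(k)$-modules. By
Proposition~\ref{prop:defect}(2), the image of $R^m:Q_{m+1}\to Q_1$ corresponds
to $V^m(N[p])$. We claim that this image has finite length for $m=3$.

By Proposition~\ref{prop:periodicity}, the map $R^3:T^1_4/p\to T^1_1/p$ is a
composite of $W(k)$-linear maps of $G$-modules
\[
T^1_4/p\xrightarrow{\ b\ }T^p_4/p\xrightarrow{\ R\ }T^p_3/p
\xrightarrow{\ s\ }T^1_1/p.
\]
Since $2p-1\ge2$, the map $R$ is zero on $\pi_{2p-1}D_4(\Z/p)$. Hence the image of
\[
R:H^1(G,T^p_4/p)\longrightarrow H^1(G,T^p_3/p)=\pi_{2p-1}Y_3(\Z/p)
\]
lies in the image of $\TR^3_{2p-1}(K;\Z/p)$. That group has finite length by
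Lemma~\ref{lem:finite}. This proves the claim.

The images of $Q_{m+1}$ in $Q_1$, for $m\ge3$, thus form a descending chain of
modules of finite length. So there is $c\ge1$ with $V^c(N[p])=V^m(N[p])$ for all
$m\ge c$. This group is zero by the last assertion of
Proposition~\ref{prop:obstruction}.
\end{proof}

The obstruction at finite level is nevertheless large.

\begin{proposition}\label{prop:infinite}
The $k$-vector space $N[p]=H^1(G,\widetilde W/p)$ has infinite dimension.
\end{proposition}

\begin{proof}
Since $\cd_pG\le1$, it surjects onto $H^1(G,W_n(\OO_C)/p)$ for every $n$. The
latter contains $H/p$, where $H=H^1_{\mathrm{cont}}(G,W_n(\OO_C))$.
The ghost map identifies $W_n(\OO_C)[1/p]$ with $C^n$, and
$H^1_{\mathrm{cont}}(G,C)\cong K$ by \cite{Tate}. So $H[1/p]$ has dimension at
least $n$ over $W(k)[1/p]$. As $H$ is derived $p$-complete, any lifts of
finitely many generators of $H/p$ generate $H$. Hence $\dim_kH/p\ge n$.
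\end{proof}

\subsection{Arbitrary perfect residue fields}
We now drop the assumption on $k$. Let $\breve K\subset C$ be the completion of
the maximal unramified extension of $K$. Its absolute Galois group is the
inertia group $I\subset G_K$, and $G_K/I=G_k$. We use the following form of
Hilbert's Theorem~90. A torsion $W(\overline k)$-module with a discrete
semilinear $G_k$-action has no higher cohomology, and if it is killed by $p$,
it is spanned by its invariants. The same holds for a finite Galois extension
of $k$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K'/K$ be finite, Galois and unramified. The functor $\TR^n$ satisfies
\'etale descent \cite[Section~3]{GH}. Applying this to $\OO_K$ and to $k$ in
\eqref{eq:localization}, and using Hilbert's Theorem~90, we get
\[
\TR^n_q(K;\QZ)=\TR^n_q(K';\QZ)^{\Gal(K'/K)}.
\]
The colimit of the groups $\TR^n_q(K';\QZ)$ is $\TR^n_q(\breve K;\QZ)$, since
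$\TR^n/p$ commutes with filtered colimits and is unchanged by $p$-completion.
Thus $\TR^n_q(\breve K;\QZ)$ is a discrete semilinear $G_k$-module with
invariants $\TR^n_q(K;\QZ)$. In particular, the source of \eqref{eq:iota}
vanishes for odd $q$ by Proposition~\ref{prop:even}. The target vanishes for odd
$q$ by \eqref{eq:modules}.

The modules $T^i_n$ are the same for $K$ and $\breve K$. For $i,j\ge1$,
Proposition~\ref{prop:sequence} and the Hochschild--Serre spectral sequence give
\[
H^j(G_K,T^i_n\otimes\QZ)=H^j\bigl(G_k,(T^i_n\otimes\QZ)^I\bigr)=0.
\]
This proves (i).

Let $N$ be the group constructed for $\breve K$. The group $G_K$ acts on
$\breve K$ and on its algebraic closure in $C$. By functoriality, the sequence
of Proposition~\ref{prop:sequence} for $\breve K$ is $G_k$-equivariant, and $V$
commutes with $G_k$. The action on $N[p^n]$ is discrete, since this group is a
quotient of a discrete module. Put $N_K=N^{G_k}$. The first term of the sequence
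has no $H^1$, so taking invariants gives the sequence in (ii). The group
$N_K[p]$ spans $N[p]$ over $\overline k$, so it is infinite by
Proposition~\ref{prop:infinite}.

Take $c$ from Proposition~\ref{prop:nilpotent}. Then $V^c$ maps $N_K[p^j]$ into
$N_K[p^{j-1}]$ for $j\ge1$, so $V^{cn}$ kills $N_K[p^n]$. On
$x\in N_K[p^{n+m}]$, the map $R^m$ is
\[
x\longmapsto p^{(i-1)m}V^m(p^mx),\qquad p^mx\in N_K[p^n].
\]
This is zero if $i\ge2$ and $m\ge n$, and also if $m\ge cn$. This proves (iii).
Since $\iota$ is injective and its cokernels are pro-zero, it is an isomorphism
of pro-abelian groups.
\end{proof}

We close with the corresponding statement for $\Z_p$-coefficients.

\begin{proposition}\label{prop:integral}
For $n,i\ge1$, the group $H^j_{\mathrm{cont}}(G_K,T^i_n)$ is zero unless $j=1$,
and there is an exact sequence
\[
0\longrightarrow\pi_{2i-1}\TR^n(X_K)\longrightarrow
H^1_{\mathrm{cont}}\bigl(G_K,\pi_{2i}\TR^n(\OO_C;\Z_p)\bigr)\longrightarrow
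N_K[p^n]\longrightarrow0.
\]
As $n$ varies, the first map is an isomorphism of pro-abelian groups.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:finite}, $\TR^n_{2i}(K;\QZ)\cong\pi_{2i-1}\TR^n(X_K)$, and
this group has finite length. By Theorem~\ref{thm:main}, the complex
$R\Gamma(G_K,T^i_n\otimes\QZ)$ is a single group $H$ of finite exponent, in
degree zero. Since $T^i_n$ is $p$-complete and $p$-torsionfree,
\[
R\Gamma_{\mathrm{cont}}(G_K,T^i_n)\simeq
R\lim_r\fib(p^r:H\to H)\simeq H[-1].
\]
Now apply Theorem~\ref{thm:main}(ii) and (iii).
\end{proof}

\appendix
\section{The computation for \texorpdfstring{$\OO_C$}{OC}}\label{app:perfectoid}

Put $X=\THH(\OO_C;\Z_p)$ and $A=W(\OO_C^\flat)$. By
\cite[Propositions~6.2 and~6.3]{BMS}, we have
$\pi_0X^{h\T}=\pi_0X^{t\T}=A$, and cyclotomic Frobenius induces the Witt
Frobenius $\varphi$ on this ring. Choose a generator $u$ of the $A$-module
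$\pi_2X^{h\T}$. Then $w=\varphi(u)$ generates $\pi_2X^{t\T}$, and
$\can(u)=\xi w$ for a generator $\xi$ of the kernel of $\theta:A\to\OO_C$.

The next proposition is the integer-graded case of
\cite[Sections~3.2 and~3.5]{ZhangTHH}; see also \cite{HesLocal} and
\cite[Proposition~7.21]{MathewTR}.

\begin{proposition}\label{prop:perfectoid}
The spectrum $\TR^n(X)$ has no odd homotopy. For $i\ge0$,
\[
T^i_n=A/\bigl(\xi\varphi(\xi)\cdots\varphi^{n-1}(\xi)\bigr)\cdot u^i,\qquad
R(au^i)=\varphi^{-1}(a\xi^i)\,u^i.
\]
In particular, $T^i_n$ is $p$-torsionfree.
\end{proposition}

\begin{proof}
By \cite[Appendix~A.1]{ZhangTHH}, the vertices and edges of
\eqref{eq:compression} have no odd homotopy, and for $i\ge0$,
\[
\pi_{2i}X^{hC_{p^j}}=A/\bigl(\xi\varphi(\xi)\cdots\varphi^j(\xi)\bigr)\cdot u^i,
\qquad
\pi_{2i}X^{tC_{p^j}}=A/\bigl(\varphi(\xi)\cdots\varphi^j(\xi)\bigr)\cdot w^i.
\]
The maps are $\ell(au^i)=a\xi^iw^i$ and $\rho(au^i)=\varphi(a)w^i$. Each $\rho$
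is bijective in these degrees. So the incidence map is surjective, and its
kernel projects isomorphically onto the first vertex. Under this
identification, $R=\rho^{-1}\ell$. Finally, $p$ and
$\xi\varphi(\xi)\cdots\varphi^{n-1}(\xi)$ form a regular sequence in the
$p$-complete domain $A$, so the quotient is $p$-torsionfree.
\end{proof}

Modulo $p$, this formula relates the towers in degrees $2$ and $2p$.

\begin{proposition}\label{prop:periodicity}
There are $W(k)$-linear maps of $G_K$-modules
\[
b:T^1_n/p\longrightarrow T^p_n/p,\qquad
s:T^p_{n+2}/p\longrightarrow T^1_n/p\qquad(n\ge1)
\]
such that $bR=Rb$ and $sb=R^2$.
\end{proposition}

\begin{proof}
Let $\varpi\in\OO_C^\flat$ be the reduction of $\xi$, and put
$e_n=1+p+\cdots+p^{n-1}$. Proposition~\ref{prop:perfectoid} gives
\[
T^i_n/p=(\OO_C^\flat/\varpi^{e_n})\cdot u^i,\qquad
R(au^i)=(a\varpi^i)^{1/p}u^i.
\]
An element $au\in(\pi_2X^{h\T})/p$ satisfies $\varphi(au)=\can(au)$ if and only
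if $a^p=a\varpi$. Since $C^\flat$ is algebraically closed, the solutions form a
line over $\F_p$. This line is stable under $G_K$. The $(p-1)$st power of a
generator is $\varpi u^{p-1}$, which is therefore $G_K$-invariant. It is also
fixed by $R$. Let $b$ be multiplication by this class.

The map $R$ kills the cokernel of $b$, because
$R(au^p)=a^{1/p}\varpi u^p=b(a^{1/p}u)$.
The kernel of $b$ at level $n+1$ consists of the classes
$a\varpi^{e_{n+1}-1}u$, and
\[
R(a\varpi^{e_{n+1}-1}u)=a^{1/p}\varpi^{e_{n+1}/p}u=0\quad\text{in }T^1_n/p,
\]
since $e_{n+1}=pe_n+1$. So $R$ kills the kernel of $b$ as well.
Given $y\in T^p_{n+2}/p$, choose $x\in T^1_{n+1}/p$ with $bx=Ry$, and put
$s(y)=Rx$. This does not depend on $x$. Hence $s$ is linear and equivariant,
and $sb=R^2$.
\end{proof}

\section{Proofs from algebraic \texorpdfstring{$K$}{K}-theory}
\label{app:power-series}

In this appendix $k$ is algebraically closed. We prove
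Proposition~\ref{prop:input} by realizing $M(L)/p$ as a retract of the
$K$-theory of
\[
B_L=\OO_L[[t]][1/p]=B_K\otimes_KL.
\]
For odd $p$, the first assertion of that proposition can also be obtained from
\cite{HM03}.

\subsection{Curves}
The link between $\TR$ and curves on $K$-theory is due to Hesselholt
\cite{HesCurves}; see also \cite{BS,McCandless}. We include the argument, because
we need naturality for the transfer. Let $\Pi_m=\{0,1,t,\ldots,t^{m-1}\}$ be the
pointed monoid with $t^m=0$, and let $B_m[a]$ be the part of weight $a$ of its
cyclic bar construction.

\begin{proposition}\label{prop:curves}
Naturally in the cyclotomic spectrum $X$, the spectrum $\Sigma\RR(X)$ is a
retract of the $p$-completion of
\[
\holim_m\TC\Bigl(X\wedge\bigvee_{a\ge1}B_m[a]\Bigr).
\]
\end{proposition}

\begin{proof}
The space $B_m[a]$ has no cells below dimension $a/m-1$, so the wedge is a
product. By \cite[Corollary~1.5]{NS}, the $m$th term is the fiber of
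\[
\varphi-\can:\prod_{a\ge1}(X\wedge B_m[a])^{h\T}\longrightarrow
\prod_{a\ge1}(X\wedge B_m[a])^{t\T}.
\]
For $m>a$, the space $B_m[a]$ is independent of $m$ and is equivalent to
$(\T/C_a)_+$. So the limit over $m$ replaces $B_m[a]$ by $(\T/C_a)_+$.
The map $\varphi$ multiplies weights by $p$. Hence the weights $a=p^j$ split off.
In these weights the two terms are $\Sigma X^{hC_{p^j}}$ and
$\Sigma X^{tC_{p^j}}$, and the maps $\can$ and $\varphi$ are $\ell$ and $\rho$.
This is the suspension of the limit over $n$ of \eqref{eq:compression}.
\end{proof}

We apply this to $\OO_L$ and to its residue field.

\begin{proposition}\label{prop:retract}
For each finite $L/K$, the spectrum $\Sigma M(L)/p$ is a retract of
$\KK(B_L)/p$. The functor $L\mapsto\Sigma E(L)$ is a retract of the functor
$L\mapsto(\KK(B_L)/p)[v^{-1}]$.
\end{proposition}

\begin{proof}
For a small $\OO_K$-linear stable $\infty$-category $\mathcal C$, the cyclotomic
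trace gives a natural map
\[
\KK\bigl(\mathcal C\otimes_{\OO_K}\OO_K[[t]]\bigr)\longrightarrow
\holim_m\TC\Bigl(\THH(\mathcal C)\wedge\bigvee_{a\ge0}B_m[a]\Bigr).
\]
Setting $t=0$ splits off $\KK(\mathcal C)$ from the source and the weight $a=0$
from the target. Take $\mathcal C=\Perf(S)$ with $S=\OO_L$ or $S=k$, so that the
source is $\KK(S[[t]])$. The ring $S[[t]]$ is noetherian and $t$-adically
complete, and $S[[t]]/p$ is finite over its $p$th powers. Hence
$\KK(S[[t]])/p\simeq\holim_m\KK(S[t]/t^m)/p$ by \cite[Theorem~F]{CMM}.
By McCarthy's theorem \cite{McCarthy}, our map is therefore a mod~$p$
equivalence on the complements of the two summands. By
Proposition~\ref{prop:curves}, $\Sigma\RR(\THH(S))/p$ is a retract of
$\KK(S[[t]])/p$, naturally in $\OO_K$-linear exact functors between these
categories.

Apply this to the forgetful functor $\Perf(k)\to\Perf(\OO_L)$ and take cofibers.
By \eqref{eq:localization} and Quillen's localization sequence
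\[
\KK(k[[t]])\longrightarrow\KK(\OO_L[[t]])\longrightarrow\KK(B_L),
\]
we obtain the first assertion. The $p$-completions of $\RR(\THH(k))$ and
$\KK(k[[t]])$ are modules over $\KK(\F_p)^\wedge_p=H\Z_p$, so they are
$K(1)$-acyclic. Thus the natural maps $\RR(\THH(\OO_L))\to M(L)$ and
$\KK(\OO_L[[t]])\to\KK(B_L)$ are $K(1)$-equivalences. The second assertion now
follows from naturality in the ring $\OO_L$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:input}}
The ring $B_L$ is a Dedekind domain. By Weierstrass preparation, the residue
fields of its closed points are finite over $L$, so they have $\cd_p\le1$.
Its fraction field is that of the complete local ring $\OO_L[[t]]$, which has
dimension two and algebraically closed residue field. This field has
$\cd_p\le2$ by a theorem of Kato, generalized by Gabber and Orgogozo \cite{GO}.

For a ring $S$, let $F(S)$ be the fiber of
$\KK(S)/p\to(\KK(S)/p)[v^{-1}]$. We use the Quillen--Lichtenbaum theorem, a
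consequence of the norm residue theorem, in the following form
\cite{RO,CM}: if $S$ is a field of characteristic different from $p$ with
$\cd_pS\le2$, then $F(S)$ is $(-1)$-truncated. The localization sequence
\[
\bigoplus_{x\text{ closed}}F(\kappa(x))\longrightarrow F(B_L)\longrightarrow
F(\operatorname{Frac}B_L)
\]
shows that $F(B_L)$ is $(-1)$-truncated. By Proposition~\ref{prop:retract}, the
fiber of $M(L)/p\to E(L)$ is $(-2)$-truncated. As $M(L)/p$ is connective, this
proves the first assertion.

For the second, we use Thomason's descent theorem \cite{Thomason}, in the
generality of \cite{RO,CM}. On a noetherian $\Z[1/p]$-scheme of finite dimension
whose residue fields have bounded $\cd_p$, the presheaf
$\mathcal K=(\KK/p)[v^{-1}]$ is an \'etale sheaf and is the limit of its
Postnikov tower. Its homotopy sheaves are $\mu_p^{\otimes i}$ in degree $2i$ and
zero in odd degrees.

Each Postnikov truncation of $\mathcal K$ satisfies descent along the pro-Galois
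cover $B_K\to\colim_LB_L$, by the Hochschild--Serre spectral sequence.
The rings $B_L$ have \'etale $p$-cohomological dimension at most three,
independently of $L$, and $\cd_pG\le1$. So in any fixed degree, neither
$\mathcal K(B_K)$ nor the homotopy fixed points of $L\mapsto\mathcal K(B_L)$
change when $\mathcal K$ is replaced by a sufficiently high truncation. Hence
\[
\mathcal K(B_K)\xrightarrow{\ \simeq\ }\bigl(L\mapsto\mathcal K(B_L)\bigr)^{hG}.
\]
By Proposition~\ref{prop:retract}, the suspension of $E(K)\to E^{hG}$ is a
retract of this equivalence.\qed

\end{document}
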